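\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Im{\operatorname{Im}}

\begin{document}

\title{Stein structures on Lefschetz fibrations with closed fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every relatively minimal Lefschetz fibration over the disk, with closed fibers of genus $g\geq 2$, is diffeomorphic to a Stein domain. So every closed symplectic $4$-manifold, after blowing up, is the union of a Stein domain and $D^2\times \Sigma_g$. It follows that a single contact structure on $S^1\times\Sigma_g$ has arbitrarily large simply connected Stein fillings, and infinitely many exotic ones when $g\geq 4$. For torus fibers we prove the opposite: neither a Dolgachev surface $E(1)_{p,q}$ minus a fiber, nor a log transformed cusp, embeds smoothly in any Stein surface. Together these results determine exactly which relatively minimal Lefschetz fibrations over $S^2$ become Stein when a fiber is removed.
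\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $X\to S^2$ be a Lefschetz fibration on a closed oriented $4$-manifold, with a regular fiber $F$ of genus $g$. Our fibrations have connected fibers and positive critical points, and Stein structures and embeddings respect orientations. A fibration is {\it relatively minimal} if no vanishing cycle bounds a disk in the fiber.

Loi--Piergallini \cite{lp} and Akbulut--Ozbagci \cite{ao} showed that a Lefschetz fibration over $D^2$ is Stein if its fibers have nonempty boundary and its vanishing cycles are homologically essential. To apply this to $X$ one removes both a fiber and a section. The first infinite families of exotic Stein fillings \cite{aems} were found in this way, and the same method appears in \cite{bv} and, recently, in \cite{as}. Smaller exotic Stein manifolds were obtained from log transforms by Akbulut \cite{a} and Akbulut--Yasui \cite{ay}. Those of \cite{a} are pieces of Dolgachev surfaces $E(1)_{p,q}$ which become Stein after several blow-ups.

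Here we ask how much of the closed manifold can be Stein. With closed fibers the usual construction is unavailable, since a closed surface is never symplectic for an exact form. It turns out that in genus at least two there is nevertheless no need to remove a section, or even to have one.

\begin{Thm}\label{main}
A Lefschetz fibration $W\to D^2$ with closed fibers of genus $g\geq 2$ admits a Stein structure on its total space if and only if it is relatively minimal. The Stein structure can be chosen so that the contact manifold $\partial W$ depends only on the mapping class of the boundary monodromy.
\end{Thm}

For elliptic fibrations there is an obstruction, and it rules out even smooth embeddings. Let $C_p$ be the result of a log transform of multiplicity $p$ on a regular fiber of the cusp neighborhood $C$, and let $\nu F$ denote an open tubular neighborhood of $F$.

\begin{Thm}\label{torus}
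Neither $E(1)-\nu F$ nor any $C_p$ with $p\geq 2$ embeds smoothly in a Stein surface.
\end{Thm}

So no Stein submanifold of a Dolgachev surface contains its log transformed cusp. Some modification, such as the blow-ups in \cite{a}, is unavoidable. The two theorems give the following classification.

\begin{Cor}\label{class}
Let $X\to S^2$ be a relatively minimal Lefschetz fibration of genus $g$. Then $X-\nu F$ admits a Stein structure if and only if either $g\geq 2$, or $g=1$ and there are no singular fibers.
\end{Cor}

Up to diffeomorphism $S^1\times S^2$ and $T^3$ have one Stein filling each \cite{e1}, \cite{we}. In higher genus, Theorem~\ref{main} makes all the manifolds $X-\nu F$ into Stein fillings of one contact manifold $(S^1\times \Sigma_g,\xi_g)$. In Section~\ref{exotic} we deduce that this contact manifold has arbitrarily large fillings, and infinitely many exotic ones if $g\geq 4$. We also show that $E(1)_{p,q}$, with no blow-ups, becomes Stein after removing a surface of genus $(p-1)(q-1)$ and square zero.

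The contact structures we use are Eliashberg--Thurston perturbations \cite{et} of the fibers of a mapping torus. Their flexibility in genus at least two is known from the work of Honda--Kazez--Mati\'c \cite{hkm} and Vogel \cite{v}, and the uniqueness statement in Lemma~\ref{unique} also follows from \cite{v}. Changing the monodromy by handles attached along curves in a fiber is a standard device for weak fillings and contact invariants \cite{e3}, \cite{gh}. To make these handles Stein we describe the contact structure by a path in $H^1(\Sigma_g;\R)$. This turns the flexibility into linear algebra, and gives an explicit model near any vanishing cycle.

\section{Contact structures from paths in $H^1(\Sigma)$}

Fix a closed oriented surface $\Sigma$ of genus $g\geq 2$. Let $V=H^1(\Sigma;\R)$, with the symplectic form $\langle a,b\rangle=\int_\Sigma a\wedge b$. For an orientation preserving diffeomorphism $\phi$ of $\Sigma$ put
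$$Y_\phi=\R\times \Sigma\,/\,(t+1,z)\sim (t,\phi(z)),$$
with the product orientation. A smooth family $u_t$ of forms, metrics or cohomology classes on $\Sigma$ will be called {\it periodic} if $u_{t+1}=\phi^*u_t$. A dot denotes the derivative in $t$.

A {\it positive pair} $(\eta,\beta)$ consists of two periodic families of $1$-forms on $\Sigma$ with
\begin{equation}\label{pair}
d\eta_t=0,\qquad d\beta_t+\dot\eta_t\wedge \eta_t>0 .
\end{equation}
It defines a $1$-form $\alpha_\epsilon=dt+\epsilon\eta_t+\epsilon^2\beta_t$ on $Y_\phi$, and
\begin{equation}\label{contact}
\alpha_\epsilon\wedge d\alpha_\epsilon=\epsilon^2\,dt\wedge (d\beta_t+\dot\eta_t\wedge\eta_t)+O(\epsilon^3).
\end{equation}
Hence $\alpha_\epsilon$ is a positive contact form for all small $\epsilon>0$. By Gray's theorem the isotopy class of its kernel is independent of $\epsilon$, and is unchanged by a homotopy of positive pairs. The kernels converge to the foliation by fibers as $\epsilon\to 0$. This foliation is taut, so the contact structure is tight \cite[\S 3.2]{et}.

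Call a periodic path $\gamma:\R\to V$ {\it positive} if $\langle\dot\gamma,\gamma\rangle>0$ everywhere. Integrating (\ref{pair}) shows that a positive pair gives a positive path $\gamma(t)=[\eta_t]$.

Conversely let $\gamma$ be positive. Choose periodic metrics on $\Sigma$, with area forms $\sigma_t$ of total area one. The periodic families of closed forms $\eta_t$ representing $\gamma$ form an affine space, which contains the harmonic family. For each such $\eta$, the families $\beta$ satisfying (\ref{pair}) form a convex set. This set contains the coexact solution of
$$d\beta_t=\langle\dot\gamma,\gamma\rangle\,\sigma_t-\dot\eta_t\wedge\eta_t,$$
which depends smoothly on $\eta$. So every positive path comes from a positive pair, and two positive pairs are homotopic if their paths are homotopic through positive paths.

\begin{Lem}\label{unique}
Positive paths exist, and any two are homotopic through positive paths. Hence all positive pairs define the same contact structure $\xi_\phi$ on $Y_\phi$, up to isotopy. Isotopic diffeomorphisms $\phi$ give contactomorphic manifolds $(Y_\phi,\xi_\phi)$.
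\end{Lem}

\begin{proof}
Since $V-\{0\}$ is connected and simply connected, nowhere zero periodic paths exist and any two of them are joined by a homotopy $\gamma_s$, $s\in[0,1]$, of such paths. Let $\perp$ denote the symplectic orthogonal. The spaces $\gamma_s(t)^\perp/\R\gamma_s(t)$ form a symplectic vector bundle over the annulus $[0,1]\times \R/\Z$. It is trivial, as is any symplectic bundle over an annulus, and its rank is $2g-2>0$. So there are periodic families $a_s(t),b_s(t)\in\gamma_s(t)^\perp$ with $\langle b_s,a_s\rangle=1$. For $0\leq r\leq 1$ and a positive integer $k$ put
$$\gamma_{s,r}=\gamma_s+r\,(a_s\cos 2\pi kt+b_s\sin 2\pi kt).$$
The part of $\dot\gamma_{s,r}$ containing the factor $k$ is orthogonal to $\gamma_s$. Therefore
\begin{equation}\label{wiggle}
\langle\dot\gamma_{s,r},\gamma_{s,r}\rangle\geq\langle\dot\gamma_s,\gamma_s\rangle+2\pi kr^2-Mr
\end{equation}
for a constant $M$ independent of $k$, $r$ and $s$. For any fixed $r_0>0$, the paths $\gamma_{s,r_0}$ are all positive when $k$ is large. This proves existence.

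Now suppose $\gamma_0$ and $\gamma_1$ are positive, hence nowhere zero. First choose $r_0$ so that $Mr_0<\langle\dot\gamma_i,\gamma_i\rangle$ for $i=0,1$, then choose $k$ as above. By (\ref{wiggle}) the paths $\gamma_{i,r}$ with $0\leq r\leq r_0$ are positive. Together with the $\gamma_{s,r_0}$ they join $\gamma_0$ to $\gamma_1$.

An isotopy of $\phi$ does not change its action on $V$. So one positive path gives a smooth family of positive pairs on the corresponding mapping tori, and Gray's theorem gives the last statement.
\end{proof}

We write $\xi_g$ for the contact structure $\xi_{\rm id}$ on $S^1\times\Sigma$. The next construction is Serre's Stein affine bundle over an elliptic curve, with the base replaced by a curve of higher genus.

\begin{Lem}\label{base}
$D^2\times\Sigma$ has a Stein structure inducing $\xi_g$ on its boundary.
\end{Lem}

\begin{proof}
Choose a complex structure on $\Sigma$ and a nonzero holomorphic $1$-form $\theta$. Choose a real function $\psi$ on $\Sigma$ with
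$$i\theta\wedge\bar\theta+i\partial\bar\partial\psi>0 .$$
A small multiple of any function which is strictly subharmonic near the zeros of $\theta$ will do. Let $w$ be the coordinate on $\C$. If $Z$ is a local primitive of $\theta$, put $\zeta=w+\bar Z$. Different choices of $Z$ change $\zeta$ by constants. So $\zeta$ and the holomorphic coordinates of $\Sigma$ define a complex structure on $\C\times\Sigma$, which induces the product orientation. The exhausting function
$$\rho=|w|^2+\psi=|\zeta|^2+|Z|^2-2\operatorname{Re}(\zeta Z)+\psi$$
is strictly plurisubharmonic, because $\operatorname{Re}(\zeta Z)$ is pluriharmonic. Thus for small $\epsilon$ the set $\{\rho\leq\epsilon^{-2}\}$ is a Stein domain, and radial scaling identifies it with $D^2\times\Sigma$. A contact form on its boundary is
$$\Im\,\partial\rho=\Im(\bar w\,dw)-2\Im(w\theta)+\Im\,\partial\psi .$$
On the boundary $w=(\epsilon^{-2}-\psi)^{1/2}e^{2\pi it}$. After dividing by $2\pi|w|^2$, the form becomes $dt+\epsilon\eta_t+\epsilon^2\beta+O(\epsilon^3)$ in the $C^1$ norm, where
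$$\eta_t=-\frac1\pi\Im(e^{2\pi it}\theta),\qquad \beta=\frac1{2\pi}\Im\,\partial\psi .$$
This pair is positive, since
$$d\beta+\dot\eta_t\wedge\eta_t=\frac1{2\pi}\,(i\partial\bar\partial\psi+2i\theta\wedge\bar\theta)>0.$$
By (\ref{contact}) the error term can be scaled to zero through contact forms.
\end{proof}

\section{Lefschetz handles are Stein}

Let $c\subset\Sigma$ be a simple closed curve which does not bound a disk. It may be separating. Choose an annulus $A=[-1,1]\times\R/\Z$ around it, with oriented coordinates $(x,y)$ and $c=\{x=0\}$.

\begin{Lem}\label{model}
There are a positive pair on $Y_\phi$ and a number $\delta>0$ such that $\eta_t=0$ and $\beta_t=x\,dy$ on $A$ whenever $|t|\leq\delta$.
\end{Lem}

\begin{proof}
Every component $P$ of $\Sigma-\operatorname{int}A$ has positive genus. So there are closed $1$-forms $u,v$, supported away from $A$, for which all the integrals $\int_P v\wedge u$ are as large as we please. Choose them so that
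$$\int_P v\wedge u+\int_{\partial P}x\,dy>0$$
for each $P$. Extend $x\,dy$ from a neighborhood of $A$ to a $1$-form $\lambda$ on $\Sigma$. Then $d\lambda+v\wedge u$ is positive near $A$ and has positive integral on each $P$. After adding to $\lambda$ a form supported away from $A$, we may assume that $d\lambda+v\wedge u>0$ everywhere. Now $(u+tv,\lambda)$ satisfies (\ref{pair}), and it remains to make this pair periodic without changing it near $t=0$.

Extend $[u]+t[v]$ from $|t|\leq 1/4$ to a nowhere zero periodic path $\gamma$. Modify $\gamma$ as in Lemma~\ref{unique}, with $r$ replaced by $r\kappa(t)$. Here $\kappa:\R/\Z\to[0,1]$ vanishes near $0$ and equals $1$ outside $(-1/4,1/4)$. The right side of (\ref{wiggle}) becomes $\langle\dot\gamma,\gamma\rangle+2\pi kr^2\kappa^2-Mr$. A small $r>0$ makes this positive for $|t|\leq 1/4$ and all $k$. A large $k$ then makes it positive everywhere.

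We now have a positive path which equals $[u]+t[v]$ near $0$. Represent it by closed forms $\eta_t$, and use a partition of unity in $t$ to arrange $\eta_t=u+tv$ near $0$. Then choose $\beta$ satisfying (\ref{pair}). The condition on $\beta_t$ is convex and involves no $t$-derivative, so another partition of unity arranges $\beta_t=\lambda$ near $0$.
\end{proof}

Let $Y'$ be obtained from $Y_\phi$ by surgery on $\{0\}\times c$, with framing one less than the framing given by the fiber. Then $Y'$ is also obtained by cutting $Y_\phi$ along $\{0\}\times\Sigma$ and regluing by a Dehn twist along $c$ \cite[\S 8.2]{gs}. So it is again a mapping torus, $Y'=Y_{\phi'}$.

\begin{Lem}\label{surgery}
The contact manifold $(Y_{\phi'},\xi_{\phi'})$ is obtained from $(Y_\phi,\xi_\phi)$ by Legendrian surgery on a knot isotopic to $\{0\}\times c$, whose contact framing is the fiber framing.
\end{Lem}

\begin{proof}
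Use the pair of Lemma~\ref{model}. On $[-\delta,\delta]\times A$ we have
$$\alpha_\epsilon=dt+\epsilon^2x\,dy .$$
So $\{0\}\times c$ is Legendrian, and the contact planes along it are tangent to the fiber.

Write the regluing as $(0^-,z)\sim(0^+,\tau(z))$, where $\tau$ is the identity outside $A$ and $\tau(x,y)=(x,y+f(x))$ on $A$. We take $f'$ to be even and supported in $(-1,1)$, with integral $\pm1$; the sign is the one which gives the surgery above. Then
$$\tau^*(x\,dy)=x\,dy+dh,\qquad h(x)=\int_{-1}^x s f'(s)\,ds ,$$
and $h$ vanishes near $\partial A$. Extend $h$ by zero. Choose a function $\kappa$ on $[-\delta,0]$ which is $0$ near $-\delta$ and $1$ near $0$. On the cut open manifold put $\beta'_t=\beta_t+\kappa(t)\,dh$ in the collar $-\delta\leq t\leq 0$ below the cut, and $\beta'_t=\beta_t$ elsewhere. Just below the cut we have $\eta_t=\tau^*\eta_t$ and $\beta'_t=\tau^*\beta_t$. Hence $(\eta,\beta')$ is smooth on $Y_{\phi'}$. It is a positive pair, since $d\beta'_t=d\beta_t$. So for small $\epsilon$ the corresponding form $\alpha'_\epsilon$ defines $\xi_{\phi'}$.

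Let $U$ be the solid torus $[-\delta,\delta]\times A$ with its corners slightly rounded, and let $U'\subset Y_{\phi'}$ be the solid torus which replaces it. The forms $\alpha_\epsilon$ and $\alpha'_\epsilon$ agree outside these solid tori and near their boundaries. The contact vector field $t\partial_t+x\partial_x$ is transverse to $\partial U$, and its dividing set consists of the two circles $\partial U\cap\{t=0\}$. So $U$ is a standard neighborhood of our Legendrian knot.

The two dividing circles are also longitudes of $U'$, and $\ker\alpha'_\epsilon$ is tight. On a solid torus with a fixed convex boundary having two longitudinal dividing curves, there is only one tight contact structure up to isotopy relative to the boundary \cite[Proposition 4.3]{h}. So the contact structure on $U'$ is the one given by Legendrian surgery.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $W$ be relatively minimal, with vanishing cycles $c_1,\dots,c_m$. Then $W=W_m$, where $W_0=D^2\times\Sigma$, and $W_j$ is obtained from $W_{j-1}$ by attaching a $2$-handle along $c_j$ in a fiber of $\partial W_{j-1}=Y_{\phi_{j-1}}$. The framing is one less than the fiber framing \cite[\S 8.2]{gs}.

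We claim that each $W_j$ has a Stein structure inducing $\xi_{\phi_j}$, up to isotopy. For $j=0$ this is Lemma~\ref{base}. Suppose it holds for $j-1$. By Lemma~\ref{surgery} the attaching circle of the next handle is isotopic to a Legendrian knot, and its framing is one less than the contact framing. By Eliashberg's theorem \cite{e2}, \cite{g}, $W_j$ is then Stein, and the contact structure on its boundary is given by Legendrian surgery. By Lemma~\ref{surgery} this is $\xi_{\phi_j}$, which proves the claim. The assertion about $\partial W$ follows from Lemma~\ref{unique}.

If $W$ is not relatively minimal, it contains a sphere of square $-1$. This violates the adjunction inequality for Stein surfaces \cite{lm}, \cite[\S 11.4]{gs}.
\end{proof}

\section{Torus fibers and log transforms}

We use two gluing formulas for Seiberg--Witten invariants. Let $B$ be a compact connected $4$-manifold with $\partial B=T^3$ and $b_2^+(B)\geq 2$. For a primitive class $\ell\in H_1(T^3)$, let $B(\ell)$ be obtained by gluing in $T^2\times D^2$ so that $\ell$ bounds the disk.

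\begin{enumerate}
\item[(i)] (Morgan--Mrowka--Szab\'o \cite{mms}.) Fix a spin$^c$ structure on $B$ whose first Chern class vanishes on $T^3$. Let $S(\ell)$ be the sum of the Seiberg--Witten invariants of its extensions to $B(\ell)$ with zero dimensional moduli space. Then, with suitable homology orientations, $S$ is the restriction of a homomorphism $H_1(T^3)\to\Z$.

\item[(ii)] (Taubes \cite{t}.) Let $X=B\cup_{T^3}B'$, and suppose a class $\varpi\in H^2(X;\R)$ restricts nontrivially to $T^3$. Then the Seiberg--Witten polynomial $SW_X\in\Z[H_2(X)]$ is the product of the images of the relative invariants $SW_B$ and $SW_{B'}$. These are formal series on $H_2(B)$ and $H_2(B')$, defined using the restrictions of $\varpi$. The relative invariant of $E(1)-\nu F$ is $\pm1$. That of $T^2\times D^2$ is $\pm (T-T^{-1})^{-1}$, where $T$ is the class of the core.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{torus}]
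Let $N$ be one of the manifolds in the theorem, and suppose it embeds in a Stein surface. Then it lies in the interior of a Stein domain $Z$. After a boundary sum with another Stein domain, we may assume $b_2^+(Z-N)\geq 2$. By Lisca--Mati\'c \cite{lm}, $Z$ embeds in a minimal complex surface $X$ of general type. Let $K$ be its canonical class, so $K^2>0$. Only the canonical spin$^c$ structure of $X$ and its conjugate have nonzero Seiberg--Witten invariants, and their values are $\pm1$ \cite{wi}. By the adjunction inequality, $K$ vanishes on every embedded torus of square zero. Hence it vanishes on every embedded $T^3$.

\medskip
{\it The case $N=C_p$.} Let $B$ be the exterior in $X$ of the multiple fiber $T$. Then $H_1(\partial B)$ has a basis $\mu,a,b$, where $\mu$ is the meridian of the fiber before the log transform, and $a,b$ are the vanishing cycles of the cusp. We have $X=B(p\mu+ra+sb)$ for some integers $r,s$. Apply (i) to the restriction of the spin$^c$ structure with class $K$. Its extensions to $X$ have classes $K+2jT$. None of these is $-K$, since $K\cdot T=0$ and $K^2>0$. So
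$$S(p\mu+ra+sb)=\pm1 .$$

In $B(a)$, the vanishing disk of $a$ and the new meridian disk form a sphere $E$ of square $-1$, which meets the new core torus once. If $L$ were a basic class of $B(a)$, so would be its reflection $L+2(L\cdot E)E$. Since $L\cdot E$ is odd, the two classes cannot both vanish on the core torus, which contradicts the adjunction inequality. So $S(a)=0$, and likewise $S(b)=0$. Then (i) gives $pS(\mu)=\pm1$, which is impossible for $p\geq2$.

\medskip
{\it The case $N=E(1)-\nu F$.} Let $B=X-\operatorname{int}N$. The restriction $H^2(B;\R)\to H^2(T^3;\R)$ is nonzero. Otherwise $H^1(B;\R)\to H^1(T^3;\R)$ would be onto by duality, and the triple cup product of $T^3=\partial B$ would vanish. So choose an integral class $\varpi$ on $B$ whose restriction to $T^3$ is Poincar\'e dual to $n\ell$, with $n\neq 0$ and $\ell$ primitive.

Since $N$ is simply connected, $H^2(N)\to H^2(T^3)$ is onto. Therefore $\varpi$ extends to $X$, and by Mayer--Vietoris $H_2(B)\to H_2(X)$ is injective. By (ii), $SW_B$ is then a finite sum, equal to $\pm SW_X$.

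The classes $\varpi$ and $K|_B$ also extend to $B(\ell)$, where they take the values $\pm n$ and $0$ on the core torus. Send each class $z\in H_2(B)$ to the monomial $x^{\varpi(z)}y^{K\cdot z}$. By (ii) for $B(\ell)$, the image of $SW_B$ is divisible by $x^n-x^{-n}$, so it vanishes at $x=1$. But the image of $SW_X$ at $x=1$ is $\pm y^{K^2}\pm y^{-K^2}\neq 0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{class}]
For $g\geq 2$ apply Theorem~\ref{main}. If $g=1$ and there are singular fibers, the fibration is that of some $E(n)$ with $n\geq 1$ \cite[Theorem 8.1.12]{gs}. Then $X-\nu F$ contains $E(1)-\nu F$, and Theorem~\ref{torus} applies. If $g=1$ and there are no singular fibers, then $X-\nu F=T^2\times D^2$, which is Stein. If $g=0$, then $X-\nu F=S^2\times D^2$, which violates the adjunction inequality.
\end{proof}

\section{Exotic Stein fillings of $S^1\times\Sigma_g$}\label{exotic}

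Recall that for $n\geq 1$ and a fibered knot $J$ of genus $h\geq 1$, the knot surgery manifold $E(n)_J$ has a Lefschetz fibration of genus $2h+n-1$ \cite{fs2}. It is relatively minimal; its vanishing cycles are described in \cite{y}. It is a twisted fiber sum of two fibrations with sections, so it has a section.

\begin{Thm}\label{fillings}
Let $g\geq 2$.
\begin{enumerate}
\item[(a)] For every relatively minimal genus $g$ Lefschetz fibration $X\to S^2$, the manifold $X-\nu F$ is a Stein filling of $(S^1\times\Sigma_g,\xi_g)$. Its diffeomorphism type determines that of $X$.
\item[(b)] $(S^1\times\Sigma_g,\xi_g)$ has simply connected Stein fillings with arbitrarily large Euler characteristic.
\item[(c)] If $g\geq 4$, it has infinitely many simply connected Stein fillings which are homeomorphic and pairwise not diffeomorphic.
\end{enumerate}
\end{Thm}

\begin{proof}
(a) The boundary monodromy of $X-\nu F$ is isotopic to the identity, so the first statement follows from the proof of Theorem~\ref{main}. By Waldhausen \cite{wa}, every diffeomorphism of $S^1\times\Sigma_g$ is isotopic to one which preserves the fibration by circles. After a further isotopy it is an isometry on each circle, so it extends over $D^2\times\Sigma_g$. This proves the second statement.

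(b) Let $\tau_1,\dots,\tau_{2g}$ be the right handed Dehn twists along a chain of $2g$ curves in $\Sigma_g$. Apply (a) to the fibrations given by the relations
$$(\tau_1\cdots\tau_{2g})^{(4g+2)k}=1,\qquad k\geq 1.$$
The curves of the chain normally generate $\pi_1(\Sigma_g)$, so the fillings are simply connected. Their Euler characteristics are $2-2g+2g(4g+2)k$.

(c) Write $g=2h+n-1$ with $n\in\{1,2\}$ and $h\geq2$. There are infinitely many fibered knots $J_i$ of genus $h$ with distinct Alexander polynomials \cite{bu}. The manifolds $E(n)_{J_i}$ are homeomorphic to $E(n)$, and their Seiberg--Witten invariants distinguish them \cite{fs1}; for $n=1$ these are the small perturbation invariants. By (a) the fillings $W_i=E(n)_{J_i}-\nu F$ are pairwise not diffeomorphic. They are simply connected, because a section gives a disk bounded by the meridian of $F$.

The $W_i$ have the same second Betti number. Since $H_1(\partial W_i)$ is torsion free, the intersection form of $W_i$ is the sum of a zero form and a unimodular form. So only finitely many forms occur. For a given boundary and intersection form there are only finitely many compact simply connected $4$-manifolds up to homeomorphism \cite[Corollary 0.4]{bo}. Hence infinitely many of the $W_i$ are homeomorphic.
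\end{proof}

\begin{Cor}
Every closed connected symplectic $4$-manifold has a blow-up which is the union of $D^2\times\Sigma_g$ and a Stein filling of $(S^1\times\Sigma_g,\xi_g)$, for some $g\geq 2$. For the Dolgachev surface $E(1)_{p,q}$, with $p,q\geq2$ relatively prime, no blow-up is needed and one can take $g=(p-1)(q-1)$.
\end{Cor}

\begin{proof}
Blow up the base points of a Donaldson pencil of large degree \cite{d}. Its fibers have genus at least two, and can be taken to be irreducible \cite{s}. So Theorem~\ref{fillings}(a) applies.

For the second statement we recall why $E(1)_{p,q}\cong E(1)_J$, where $J$ is the $(p,q)$ torus knot. The exterior of $J$ is Seifert fibered over a disk, with exceptional fibers of orders $p$ and $q$. So its product with $S^1$ is $T^2\times D^2$ after log transforms of multiplicities $p$ and $q$ on parallel tori. Both manifolds are obtained by gluing this piece to $E(1)-\nu F$. Every orientation preserving diffeomorphism of $T^3$ extends over $E(1)-\nu F$ \cite[Theorem 8.3.11]{gs}, so the gluing does not matter. Since $J$ has genus $(p-1)(q-1)/2$, Theorem~\ref{fillings}(a) applies with $g=(p-1)(q-1)$.
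\end{proof}

\section{Epilogue}

The Stein structures of Theorem~\ref{main} are structures on the smooth total space. The projection to $D^2$ is not holomorphic, and the fibers are not symplectic for the Stein form. We have not shown that this form is deformation equivalent to one for which the fibers are symplectic. Our argument also leaves Theorem~\ref{fillings}(c) open for $g=2$ and $g=3$, where the construction provides only finitely many knots.

\end{document}
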